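# Stable infinite-time singularities of Lagrangian mean curvature flow in arbitrary Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Su, Tsai and Wood constructed Lagrangian mean curvature flows in flat complex tori of dimension $m\ge3$ in which one Lawlor neck pinches off at infinite time. We remove the flatness assumption, include $m=2$, and allow any number of components and necks. We also prove that the singularity persists under small Hamiltonian perturbations of the initial data. The neck sizes follow an explicit gradient flow on the intersection graph. The curvature grows like $t^{1/(m-2)}$ for $m\ge3$, and is comparable to $e^{\sqrt{\mu t}}$ for $m=2$, where $\mu/\pi$ is an eigenvalue of a graph Laplacian. The mean curvature tends to zero uniformly.

## 1. Introduction

### 1.1 Previous results

Su–Tsai–Wood [STW] considered two flat special Lagrangian subtori of a flat torus $\mathbb C^m/\Gamma$, $m\ge3$, meeting at one point where the angle criterion holds. They constructed immortal flows converging to the union, with a Lawlor neck of size comparable to $t^{-1/(m-2)}$, and found the leading-order ODE for the neck size. Their error estimates use flatness, and they left the general case open. Stolarski–Su [SS] proved that these flows have bounded mean curvature for suitable parameters.

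For $m=2$, Lotay–Oliveira [LO] found circle-invariant flows in Gibbons–Hawking spaces that converge to chains of special Lagrangian spheres. For circle-invariant data with a concave profile close to such a chain, Lee–Tsai [LT] proved that $H\to0$ and that $\log\max|A|$ is comparable to $\sqrt t$. They also refine the rate for particular Gibbons–Hawking metrics, and I claim no priority for the leading constant in that symmetric setting. Stability of certain *finite*-time neck pinches of surfaces is due to Székelyhidi [Sz].

To my knowledge, all previous infinite-time Lawlor neck pinches require flatness or circle symmetry, and none was known to be stable under general Hamiltonian perturbations.

### 1.2 Setting

Let $(M,g,J,\omega,\Omega)$ be a Calabi–Yau manifold of complex dimension $m\ge2$, not necessarily compact or complete. Let $X=X_1\cup\dots\cup X_n$, $n\ge2$, be a connected union of closed, connected, embedded special Lagrangians with $\operatorname{Im}\Omega|_{X_b}=0$. We assume that they meet transversally and without triple points. The intersection points are called *nodes*.

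At each node $e$ we fix an order $X_{e^-},X_{e^+}$ of the two components, and assume the *angle criterion*. This says that some identification of $(T_eM,g,J,\Omega)$ with $\mathbb C^m$ takes the two tangent planes to
$$\Pi_-=\mathbb R^m,\qquad \Pi_+=\operatorname{diag}(e^{i\phi_1},\dots,e^{i\phi_m})\mathbb R^m,\qquad \phi_j\in(0,\pi),\quad \sum\phi_j=\pi .$$
For $m=2$ both orders satisfy it. For $m=3$ exactly one order does.

Let $L_e$ be the Lawlor neck asymptotic to $\Pi_-\cup\Pi_+$, normalised as in §2.1. Its flux $\kappa_e>0$ depends only on the angles, and equals $\pi$ if $m=2$. Put $V_b=\operatorname{Vol}(X_b)$.

### 1.3 Results

The simplest case already contains the main theorem of [STW].

**Theorem A.** *Let $n=2$, and suppose $e^-=1$ at every node. Put $\beta=(V_1^{-1}+V_2^{-1})\sum_e\kappa_e$. Let $N_0$ be the connected sum of §3.1 with sufficiently small necks, or any sufficiently $C^2$-small Hamiltonian perturbation of it.*

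*Then the mean curvature flow $N_t$ is smooth and embedded for all $t\ge0$. It converges to $X_1\cup X_2$, smoothly away from the nodes. At each node, $s(t)^{-1}N_t\to L_e$ locally smoothly, where*
$$s(t)=(1+o(1))\Big(\frac{m-2}{2}\beta t\Big)^{-\frac1{m-2}}\quad(m\ge3),\qquad s(t)\asymp e^{-\sqrt{\beta t}}\quad(m=2).$$
*Moreover $\max|A|\asymp s^{-1}$ and $\max|H|=O(s^{m-1})$.*

Here $\asymp$ means that the ratio stays between two positive constants.

For the general case, give $\mathbb R^n$ the inner product $\langle x,x'\rangle=\sum V_bx_bx_b'$ and set
$$\mathbb V=\Big\{x:\sum V_bx_b=0\Big\},\qquad y_e(x)=x_{e^-}-x_{e^+},\qquad \mathcal E(x)=\frac2{m+2}\sum_e\kappa_e|y_e(x)|^{\frac{m+2}2}.$$
Let $S$ be the unit sphere of $\mathbb V$, and let $S^+\subset S$ be the set where all $y_e>0$. Write $\hat x=x/|x|$. A critical point $\xi\in S^+$ of $\mathcal E|_S$ satisfies
$$\nabla\mathcal E(\xi)=\mu\xi,\qquad \mu=\sum_e\kappa_e\,y_e(\xi)^{(m+2)/2}>0 .$$
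For small $x$ with $\hat x\in S^+$, §3.1 constructs a connected sum $N^x$ whose neck sizes are proportional to $\sqrt{y_e(x)}$.

Say that a Lagrangian mean curvature flow *pinches with profile $\xi$* if it is smooth and embedded for all $t\ge0$, and there is a function $\varepsilon(t)>0$ such that the following hold as $t\to\infty$.

1. $N_t\to X$ as varifolds, and smoothly away from the nodes.
2. In a chart centred at any node $e$, $\varepsilon^{-1}N_t\to\sqrt{y_e(\xi)}\,L_e$ locally smoothly.
3. $\varepsilon=(1+o(1))\big(\frac{m-2}2\mu t\big)^{-1/(m-2)}$ if $m\ge3$, and $\varepsilon\asymp e^{-\sqrt{\mu t}}$ if $m=2$.
4. $\varepsilon\max|A|\to\max_e\big(y_e(\xi)^{-1/2}\max|A_{L_e}|\big)$, and $\max|H|=O(\varepsilon^{m-1})$.

**Theorem B.**

(a) *Let $\xi\in S^+$ be a local minimum of $\mathcal E|_S$ that is isolated among critical points. Let $\mathcal K_0\subset S^+$ be a compact set of points whose negative gradient trajectories stay in $S^+$ and converge to $\xi$. If $\hat x\in\mathcal K_0$ and $|x|$ is small, then the flow from $N^x$ pinches with profile $\xi$. So does the flow from every sufficiently $C^2$-small Hamiltonian perturbation of $N^x$.*

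(b) *For every nondegenerate critical point $\xi\in S^+$, there are arbitrarily small $x$ such that the flow from $N^x$ pinches with profile $\xi$.*

(c) *Suppose $X$ is a chain, meaning $e^+=e^-+1$ at every node. Consecutive components may meet several times. Then $S^+$ contains exactly one critical point, and (a) applies to it for every compact $\mathcal K_0\subset S^+$.*

Section 8 gives examples in compact simply connected Calabi–Yau manifolds of every dimension $m\ge2$. The results concern necks of comparable sizes. Nothing is claimed when $\hat x$ approaches the boundary of $S^+$.

### 1.4 Method

We follow the actual flow instead of perturbing an approximate one. The Lagrangian angle $\theta$ solves the heat equation exactly in any Calabi–Yau manifold, and Stokes' theorem controls its mean on each component. This gives $|\theta|\le C\varepsilon^m$. An elliptic argument on each time slice then shows that so small an angle forces the Lagrangian to be close to some $N^x$.

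Several ideas come from earlier work.

- The flux balance on a directed graph is from Joyce [J, §9]. Its role as the driving force of the flow is from [STW].
- Primitives of the Liouville form were used along the flow by Neves [N].
- Blow-up arguments ending in a Liouville theorem for the heat equation appear in [STW, SS].
- Haiden–Katzarkov–Kontsevich–Pandit [HKKP] proposed gradient flows on quivers as models for semistable geometric flows. See also Lam [Lam].

**Conventions.** We take $\omega=g(J\cdot,\cdot)$ and orient Lagrangians by $\operatorname{Re}\Omega$, so that $\Omega|_N=e^{i\theta}dV$ with $|\theta|<\pi/2$. We use these standard facts [Sm]:

- The flow preserves the Lagrangian condition, $H=J\nabla\theta$, and $\partial_t\theta=\Delta\theta$.
- A bound for $|A|$ on a parabolic ball bounds all derivatives of $A$ on a smaller one.
- A closed flow in a compact region continues as long as $|A|$ is bounded.

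Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

## 2. Local models

### 2.1 Lawlor necks

For $a_1,\dots,a_m>0$ put
$$P(s)=\frac{\prod_j(1+a_js^2)-1}{s^2},\qquad \psi_j(s)=\int_{-\infty}^s\frac{a_j\,ds'}{(1+a_js'^2)\sqrt{P(s')}},$$
$$L=\Big\{\Big(e^{i\psi_j(s)}\sqrt{a_j^{-1}+s^2}\;\eta_j\Big)_{j=1}^m:\ s\in\mathbb R,\ \eta\in S^{m-1}\Big\}.$$
By Lawlor [L] (see also [J]), $L$ is an embedded special Lagrangian asymptotic to $\Pi_-\cup\Pi_+$, with $\phi_j=\psi_j(\infty)$. Every set of angles satisfying the angle criterion occurs, and determines $L$ up to dilation.

Relative to either plane, write $z=q+Jp$ with $q,p\in\Pi_\pm$. The form $\lambda_0=\frac12(p\cdot dq-q\cdot dp)$ is the same for both planes, and $d\lambda_0=-\omega_0$. On $L$,
$$\lambda_0=df_L,\qquad f_L=-\int_0^s\frac{ds'}{2\sqrt{P(s')}} .$$
We define $L_e$ and $\kappa_e$ by
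$$\int_{\mathbb R}\frac{ds}{2\sqrt P}=1\ \ (m\ge3),\qquad a_1a_2=1\ \ (m=2),\qquad \kappa_e=\frac{|B^m|}{\sqrt{a_1\cdots a_m}},$$
where $|B^m|$ is the volume of the unit ball.

The ends of $L_e$ are graphs $p=dw_\pm(q)$ over $\Pi_\pm$. Fix the additive constants by $f_L=w_\pm-\frac12q\cdot dw_\pm$. Expanding the formulas at $s=\pm\infty$ gives
$$dw_\pm=\mp\frac{\kappa_e}{|S^{m-1}|}\frac q{|q|^m}+O(|q|^{-m-1}),\qquad |\nabla^kw_\pm|\le C_k|q|^{2-m-k}\quad(k\ge1),\tag{2.1}$$
$$w_\pm=\mp\tfrac12+O(|q|^{2-m})\ \ (m\ge3),\qquad w_\pm=\mp\tfrac12\log|q|+O(1)\ \ (m=2).\tag{2.2}$$

### 2.2 A neighbourhood of $X$

At each node choose a Darboux chart $B_{4r_0}\subset\mathbb C^m$ in which $g$ and $\Omega$ are standard at the origin and the two branches are exactly $\Pi_\pm$. To obtain it, start from any Darboux chart with the correct differential. Each branch is the graph of the differential of a function vanishing to third order, and two successive symplectic shears straighten the branches.

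By the relative form of Weinstein's theorem, after shrinking $r_0$, each $X_b$ has a Lagrangian neighbourhood $U_b\subset T^*X_b$ that is given by the coordinates $(q,p)$ over $|q|<3r_0$. Take the $U_b$ relatively compact, and so thin that they overlap only inside the balls $B_{r_0}$. On $U=\bigcup U_b$ define
$$\lambda=p\cdot dq-\tfrac12d\big(\chi(|q|/r_0)\,q\cdot p\big).$$
Here $p\cdot dq$ is the tautological form of $T^*X_b$, and the second term is supported in the charts. On the overlaps $\lambda=\lambda_0$. So $\lambda$ is well defined, and $d\lambda=-\omega$.

A Lagrangian $N\subset U$ is *exact* if $\lambda|_N=df$. Hamiltonian isotopies within $U$ preserve exactness. Wherever an exact $N$ is a graph over $X_b$, it is the graph of $du_b$, where
$$u_b=f+\tfrac12\chi(|q|/r_0)\,q\cdot p.\tag{2.3}$$

Along a mean curvature flow in $U$, the pullback of $\lambda$ has time derivative $d(\lambda(H))-\omega(H,\cdot)=d(\lambda(H)+\theta)$. So exactness is preserved, and we may take $\partial_tf=\theta+\lambda(Z)$ in any parametrisation with velocity $Z$. In the graph parametrisation $Z$ is vertical, and (2.3) gives
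$$\partial_tu_b=\theta.\tag{2.4}$$

The angle of the graph of $du$ is a smooth function $\Theta(q,du,\nabla^2u)$ when $du$ and $\nabla^2u$ are small. Since $X_b$ is special Lagrangian, $\Theta(q,0,0)=0$ and the linearisation at $u=0$ is the Laplacian of $X_b$. Hence
$$\theta=\Delta_{X_b}u+O(|du|^2+|\nabla^2u|^2).\tag{2.5}$$

Finally, let $r=\min(|z|,3r_0)$ in the charts and $r=3r_0$ elsewhere.

## 3. Neck-like Lagrangians

Fix a compact set $\mathcal K\subset S^+$. Constants may depend on $M$, $X$ and $\mathcal K$.

### 3.1 The connected sums

For small $x\in\mathbb V$ with $\hat x\in\mathcal K$, define a small number $\varepsilon$ and a weight $\rho$ by
$$|x|=\varepsilon^2\ell,\qquad \ell=\begin{cases}1&m\ge3,\\ \log(1/\varepsilon)&m=2,\end{cases}\qquad \rho=\sqrt{r^2+\varepsilon^2}.$$
Note that $\varepsilon^m/|x|\to0$ as $\varepsilon\to0$, in every dimension. Put
$$s_e=\varepsilon\sqrt{y_e(\hat x)},\qquad W_\pm(q)=\tfrac12(x_{e^-}+x_{e^+})+s_e^2\,w_\pm(q/s_e).$$
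By (2.1) and (2.2), $W_\pm-x_{e^\pm}$ and its derivatives are $O(\varepsilon^m)$ on $r_0\le|q|\le2r_0$.

Define $N^x$ to be $s_eL_e$ near each node, continued over $X_b$, $b=e^\pm$, as the graph of the differential of
$$u^x_b=x_b+\chi(|q|/r_0)(W_\pm-x_b).$$
Outside the charts, $N^x$ coincides with $X$. The Lagrangian $N^x$ is exact. Its primitive equals $\frac12(x_{e^-}+x_{e^+})+s_e^2f_L$ on the necks, and $x_b$ on $X_b$ outside the charts. On the graphical parts,
$$|\nabla^ku_b^x|\le C_k\varepsilon^mr^{2-m-k}\qquad(k\ge1).\tag{3.1}$$

**Lemma 3.1.** *For small $\varepsilon$, $N^x$ is embedded, has a tubular neighbourhood of radius $c\rho$, and satisfies*
$$|\nabla^kA|\le C_k\rho^{-1-k},\qquad|\theta|\le C\varepsilon^m\rho^{1-m}.$$

*Proof.* Let $\varepsilon\to0$ and rescale by $\rho^{-1}$ at any sequence of points. By (3.1), on a ball of fixed small radius a subsequence converges smoothly, with multiplicity one. The limit is a piece of a Lawlor neck, of a plane, or of $X$ away from the nodes. This proves everything except the angle bound.

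On the neck, $\operatorname{Im}\Omega$ restricts to the same form as $\operatorname{Im}(\Omega-\Omega_0)$. The latter form vanishes at the origin, so $\theta=O(\varepsilon)$ where $r=O(\varepsilon)$. It also restricts to zero on $\Pi_\pm$. Therefore, on the graphical part with $|q|\le r_0$,
$$|\theta|\le C\big(|dW_\pm|+r|\nabla^2W_\pm|\big)\le C\varepsilon^mr^{1-m}.$$
On the rest of $N^x$, use (2.5) and (3.1). ∎

### 3.2 Nearby Lagrangians

Fix points $o_b\in X_b$ outside the charts. Let $N\subset U$ be a closed connected exact Lagrangian that meets the cotangent fibre over each $o_b$ once. Its *period vector* $x(N)$ is the orthogonal projection to $\mathbb V$ of the vector of values of $f$ at these $n$ points. It does not depend on the additive constant in $f$, and $x(N^x)=x$. We always compute $\varepsilon$, $\ell$ and $\rho$ from $x=x(N)$.

Put $\gamma=m-\frac12$. We will use that $1<\gamma<m$ and $2\gamma\ge m+1$.

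**Definition.** $N$ is *neck-like* if $\hat x\in\mathcal K$, $\varepsilon$ is small, and $N$ is the normal exponential graph over $N^x$ of a field $v$ with
$$D(N):=\sup\,(\rho/\varepsilon)^\gamma\big(\rho^{-1}|v|+|\nabla v|\big)\le\delta .$$
It is *$K$-regular* if, in addition,
$$\rho|A|\le K,\qquad|\theta|\le K\varepsilon^m\rho^{1-m}.$$

We fix $\delta$ small and $R$ large, independently of $K$, so that every neck-like $N$ has the following two properties.

**(G1)** $N$ is embedded, and $\operatorname{Vol}(N\cap B_s)\le Cs^m$ for all balls $B_s$. For $z\in N$, the set $N\cap B(z,\delta\rho(z))$ is a graph in normal coordinates with Lipschitz constant at most $C\delta$. We take $\delta$ so small that every entire minimal graph with this Lipschitz bound is a plane. This is possible by Allard's regularity theorem.

**(G2)** $N$ is the union of the graphs $\Gamma_b$ of $du_b$ over $X_b\cap\{r\ge R\varepsilon\}$ and of tubes $T_e\cong S^{m-1}\times[0,1]$. Each tube lies in $B_{2R\varepsilon}$ and has intrinsic diameter $O(\varepsilon)$. With $C_0$ independent of $R$,
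$$r^{-1}|du_b|+|\nabla^2u_b|\le C_0(\varepsilon/r)^\gamma.\tag{3.2}$$
Conversely, at corresponding points,
$$\rho^{-1}|v|+|\nabla v|\le C\big(r^{-1}|du_b|+|\nabla^2u_b|+(\varepsilon/r)^m\big).\tag{3.3}$$
We take $R$ so large that (2.5) applies to $u_b$ and $\Theta$ is uniformly elliptic in the range (3.2).

These properties follow from Lemma 3.1. For (3.2) and (3.3), note that each left side is comparable to the rescaled distance between a point and its base point, plus the angle between the tangent planes there. Now use (3.1) and the triangle inequality.

Both $x(N)$ and $D(N)$ are continuous under $C^1$ exact deformations. So by Lemma 3.1 there is a $K$ with the following property. If $\hat x\in\operatorname{int}\mathcal K$, then all exact Lagrangians sufficiently $C^2$-close to $N^x$ are $K$-regular.

### 3.3 Flux

Let $N$ be neck-like and $R\varepsilon\le s\le r_0$. Let $I_e^\pm(s)$ be the integral of $\operatorname{Im}\Omega$ over the cylinder
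$$[0,1]\times\partial\{q\in\Pi_\pm:|q|\le s\}\ni(\tau,q)\mapsto(q,\tau\,du_{e^\pm}(q)).$$
We have $\Omega=\Omega_0+O(|z|)$, and the part of $\operatorname{Im}\Omega_0$ that is linear in $dp$ is $\sum_jdp_j\wedge\iota_{\partial_{q_j}}(dq_1\wedge\dots\wedge dq_m)$. Hence
$$I_e^\pm(s)=\int_{|q|=s}\Big(\partial_ru_{e^\pm}+O\big(|du_{e^\pm}|\,(s+|\nabla^2u_{e^\pm}|)\big)\Big).\tag{3.4}$$

The form $\operatorname{Im}\Omega$ is closed, vanishes on $X$, and equals $\sin\theta\,dV$ on $N$. Stokes' theorem gives
$$I_e^\pm(s)-I_e^\pm(R\varepsilon)=\int_{\Gamma_{e^\pm}\cap\{|q|\le s\}}\sin\theta,\qquad I_e^-(R\varepsilon)+I_e^+(R\varepsilon)=\int_{T_e}\sin\theta,\tag{3.5}$$
where the first integral is taken in the chart at $e$. It also gives
$$\int_{\Gamma_b}\sin\theta=-\sum_{e^-=b}I_e^-(R\varepsilon)-\sum_{e^+=b}I_e^+(R\varepsilon).\tag{3.6}$$
Put $F_e=I_e^-(R\varepsilon)$. By (3.2), (3.4) and (3.6), every neck-like $N$ satisfies
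$$|F_e|\le C\varepsilon^m,\qquad\Big|\int_{\Gamma_b}\sin\theta\Big|\le C\varepsilon^m.\tag{3.7}$$

## 4. A small angle forces the model shape

**Lemma 4.1.** *Let $L'\subset\mathbb C^m$ be a connected, properly embedded, exact special Lagrangian. Suppose that outside a compact set it consists of the graphs of $du_\pm$ over $\Pi_\pm$, where $|du_\pm|=O(|q|^{1-m})$ and $|\nabla^2u_\pm|\to0$. Let*
$$F=\lim_{s\to\infty}\int_{|q|=s}\partial_ru_- .$$
*If $m=2$, assume $F>0$. Then $L'=\sigma L_e$ for some $\sigma>0$, and $F=\kappa_e\sigma^m$.*

*Proof.* As in (3.4) and (3.5), the limit $F$ exists. It equals the integral of $\operatorname{Im}\Omega_0$ over a chain bounded by a cross-section of the end at $\Pi_-$. By (2.1), its value for $\sigma L_e$ is $\kappa_e\sigma^m$.

Let $m\ge3$. Interior estimates give $|\nabla^ku_\pm|=O(|q|^{2-m-k})$ for $k\ge1$, so $L'$ is asymptotically conical with rate $2-m<0$. We use the following theorem of Imagi–Joyce–Oliveira dos Santos [IJO, Theorem 1.1].

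> A closed, embedded, exact, asymptotically conical special Lagrangian in $\mathbb C^m$, $m\ge3$, asymptotic at a negative rate to two transverse special Lagrangian planes, is an $SU(m)$ rotation of a Lawlor neck.

The rotation respects the order of the planes, because the angles of the reversed pair sum to $(m-1)\pi$. After permuting coordinates, it is a real orthogonal map that mixes only coordinates with equal $\phi_j$, hence with equal $a_j$. Such a map preserves the neck. So $L'=\sigma L_e$.

Let $m=2$. After hyperkähler rotation, $L'$ is a complex curve. Choose linear complex coordinates $Z_1,Z_2$ with axes $\Pi_\pm$ and with $dZ_1\wedge dZ_2=\operatorname{Im}\Omega_0+i\omega_0$. Each end of $L'$ is a punctured disc, and $Z_1Z_2$ is bounded on $L'$. Hence $Z_1Z_2$ is a constant $c$. Since $L'$ is smooth and connected, $c\ne0$ and $L'=\{Z_1Z_2=c\}$.

The integral of $dZ_1\wedge dZ_2$ over a chain bounded by the cross-section is a fixed nonzero multiple of $c$. By exactness it equals $F$. So $F$ determines $L'$, and $L'=\sqrt{F/\pi}\,L_e$. ∎

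From now on, $o(1)$ denotes a quantity bounded by a function of $\varepsilon$ that tends to zero with $\varepsilon$. That function, and the constants, may depend on $K$.

**Proposition 4.2.** *Let $N$ be $K$-regular with $\varepsilon$ small, and put $\zeta=1-\chi(r/R\varepsilon)$. Then:*

(a) $|du_b|\le C\varepsilon^mr^{1-m}$;

(b) $D(N)=o(1)$;

(c) $\displaystyle\int_{X_b}\zeta\,\theta\,dV_{X_b}=-V_b\,\varepsilon^m\big((\nabla\mathcal E(\hat x))_b+o(1)\big)$.

*If $m=2$, the term $o(1)$ in (c) is $O(1/\ell)$.*

*Proof.* **Step 1: proof of (a).** Near each node replace $u_b$ by $c+\zeta(u_b-c)$, where $c$ is a value of $u_b$ on the annulus $R\varepsilon\le r\le2R\varepsilon$. This gives a smooth function $\tilde u$ on all of $X_b$, with $|\nabla^2\tilde u|\le C$ where $r\le2R\varepsilon$. By (2.5), (3.2) and $2\gamma\ge m+1$, the function $h=\Delta\tilde u$ satisfies
$$|h|\le C\varepsilon^m\rho^{1-m}+C(\varepsilon/\rho)^{m+1}.$$
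Thus $|h|\le C\varepsilon^m\rho^{-m}$ and $\|h\|_{L^1}\le C\varepsilon^m$.

The gradient bound for the Green function of $X_b$ gives
$$|d\tilde u(q)|\le C\int_{X_b}\operatorname{dist}(q,q')^{1-m}|h(q')|\,dq' .$$
The ball of radius $c\,r(q)$ about $q$, with $c$ small, contributes at most $C\varepsilon^mr^{-m}\cdot r$. Its complement contributes at most $Cr^{1-m}\|h\|_{L^1}$. This proves (a) for $r\ge2R\varepsilon$, and (3.2) covers the remaining annuli. Integrating (a),
$$|u_b-u_b(o_b)|\le\begin{cases}C\varepsilon^mr^{2-m}&m\ge3,\\ C\varepsilon^2(1+|\log r|)&m=2.\end{cases}\tag{4.1}$$

**Step 2: second derivatives.** Work on a ball of radius $c\,r(q)$, where $r(q)\ge2R\varepsilon$. The curvature bound gives $r|\nabla^3u_b|+r|\nabla\theta|\le C$. Also $|\theta|\le C(\varepsilon/r)^m$. Interpolation with $\alpha=1/(4m)$ yields
$$|\theta|+r^\alpha[\theta]_\alpha\le C(\varepsilon/r)^{m-1/4}.$$
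Write $\theta=\int_0^1\frac d{d\tau}\Theta(q,\tau du_b,\tau\nabla^2u_b)\,d\tau$. This is a uniformly elliptic linear equation for $u_b$. It has no zeroth-order term, and its coefficients have scale-invariant Lipschitz bounds. The Schauder estimate and (a) give
$$|\nabla^2u_b|\le C(\varepsilon/r)^{m-1/4}.$$
By (3.3), for every $R'\ge4R$,
$$\sup_{r\ge R'\varepsilon}(\rho/\varepsilon)^\gamma\big(\rho^{-1}|v|+|\nabla v|\big)\le CR'^{-1/4}.\tag{4.2}$$

**Step 3: the flux.** The two integrals in (3.5) are $O(\varepsilon^ms)$ and $O(\varepsilon^{m+1})$. Using (3.4), (3.2) and (a), we obtain
$$\int_{|q|=s}\partial_ru_{e^\pm}=\mp F_e+O\big(\varepsilon^m(s+\varepsilon/s)\big),\qquad R\varepsilon\le s\le r_0.\tag{4.3}$$

Suppose $m=2$, and let $\bar u_\pm(s)$ be the mean of $u_{e^\pm}$ on $|q|=s$. Divide (4.3) by $2\pi s$ and integrate:
$$\bar u_\pm(r_0)-\bar u_\pm(R\varepsilon)=\mp\frac{F_e}{2\pi}\ell+O(\varepsilon^2).$$
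By (4.1), $\bar u_-(r_0)-\bar u_+(r_0)=y_e(x)+O(\varepsilon^2)$. On $T_e$ we have $|df|=|\lambda_0|\le C\varepsilon$, so (2.3) gives $\bar u_-(R\varepsilon)-\bar u_+(R\varepsilon)=O(\varepsilon^2)$. Therefore $y_e(x)=F_e\ell/\pi+O(\varepsilon^2)$, that is,
$$F_e=\varepsilon^2\big(\pi\,y_e(\hat x)+O(1/\ell)\big)\qquad(m=2).\tag{4.4}$$

**Step 4: the necks.** Take any sequence of $K$-regular Lagrangians with $\varepsilon\to0$. After passing to a subsequence, $\hat x\to\xi\in\mathcal K$ and $\varepsilon^{-m}F_e\to F$. In the chart at $e$, $\varepsilon^{-1}N^x\to\sqrt{y_e(\xi)}L_e$.

The rescaled fields $v$ are locally bounded in $C^2$. So a subsequence of $\varepsilon^{-1}N$ converges in $C^{1,\alpha}_{\rm loc}$ to a properly embedded normal graph $L'$ over this neck. The limit is an exact $C^{1,1}$ Lagrangian with zero angle. It is therefore minimal, and so smooth.

By Steps 1 and 2, its ends are as in Lemma 4.1. Its flux is $F$, as one sees by taking $s=R'\varepsilon$ in (4.3) and then letting $R'\to\infty$. If $m=2$, then $F=\pi y_e(\xi)>0$ by (4.4). Thus $L'=\sigma L_e$ and $F=\kappa_e\sigma^m$.

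We claim that $\sigma^2=y_e(\xi)$. For $m=2$ this follows from the value of $F$. For $m\ge3$, normalise $f$ so that $u_b(o_b)=x_b$ for all $b$. By (a), (2.3) and (4.1), on $\Gamma_b$ we have
$$|\varepsilon^{-2}f-\hat x_b|\le C(\varepsilon/r)^{m-2}.$$
So $\varepsilon^{-2}f$ subconverges to a primitive of $\lambda_0$ on $L'$ with limits $\xi_{e^-}$ and $\xi_{e^+}$ at the two ends. On $\sigma L_e$ these limits differ by $\sigma^2$. This proves the claim.

Hence the rescaled fields $v$ tend to zero in $C^1_{\rm loc}$. Together with (4.2), this gives $D(N)\to0$. Since the sequence was arbitrary, we have proved (b), and also
$$F_e=\varepsilon^m\big(\kappa_e\,y_e(\hat x)^{m/2}+o(1)\big).\tag{4.5}$$

**Step 5: proof of (c).** On $\Gamma_b$ we have $dV_N=(1+O((\varepsilon/r)^\gamma))\,dV_{X_b}$. Also $|\theta|\le C\varepsilon^mr^{1-m}\le C\varepsilon$. Since $\gamma>1$, these facts and (3.5), (3.6) give
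$$\int_{X_b}\zeta\theta\,dV_{X_b}=\int_{\Gamma_b}\sin\theta+O(\varepsilon^{m+1})=-\sum_{e^-=b}F_e+\sum_{e^+=b}F_e+O(\varepsilon^{m+1}).$$
On the other hand,
$$V_b(\nabla\mathcal E)_b=\sum_{e^-=b}\kappa_ey_e^{m/2}-\sum_{e^+=b}\kappa_ey_e^{m/2}.$$
Now apply (4.5), or (4.4) if $m=2$. ∎

## 5. The flow keeps the angle small

Call a smooth flow $(N_t)_{0\le t\le T}$ *controlled* if $N_0$ is $K$-regular, every $N_t$ is neck-like, and $\varepsilon(t)\le2\varepsilon_0$, where $\varepsilon_0=\varepsilon(0)$.

**Proposition 5.1.** *Given $K$, there are $K'$ and $\varepsilon_*>0$, independent of $T$, with the following property. In every controlled flow with $\varepsilon_0\le\varepsilon_*$, each $N_t$ is $K'$-regular, and $|\theta|\le K'\varepsilon(t)^m$ for $t\ge1$.*

*Proof.* It suffices to prove uniform bounds along an arbitrary sequence of controlled flows, indexed by $i$, with $\varepsilon_0\to0$. We pass to subsequences freely.

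By the maximum principle, $|\theta|\le K\varepsilon_0$. By (2.4) and the definition of $\varepsilon$,
$$|\dot x|\le C\max_b|\theta(o_b,t)|,\qquad \frac{|\dot\varepsilon|}\varepsilon\le\frac{|\dot x|}{|x|},\tag{5.1}$$
where $\theta$ on $\Gamma_b$ is regarded as a function on $X_b$. In particular $|\frac d{dt}\varepsilon^2|\le C\varepsilon_0$.

**Step 1: curvature.** Suppose that the spacetime maximum $Q_i$ of $\rho|A|$ tends to infinity. Rescale parabolically at a point where it is attained, so that $|A|=1$ there. The rescaled flows are defined for times in $[-s_i,0]$.

The function $\rho$ is uniformly Lipschitz in space, and $\rho^2$ is uniformly Lipschitz in time. So the rescaled flows satisfy $|A|\le1+o(1)$ on every fixed backward parabolic ball.

Suppose $s_i\to0$. Let $\varphi$ be an ambient cutoff on the unit ball, equal to $1$ at the centre. On this ball, the evolution equation of $A$ gives $(\partial_t-\Delta)|A|^2\le-2|\nabla A|^2+C$. Hence $(\partial_t-\Delta)(\varphi^2|A|^2)\le C$. The maximum principle gives $1\le CK^2Q_i^{-2}+Cs_i$, a contradiction.

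So $s_i$ is bounded below. By the interior estimates, the final slices converge smoothly to a submanifold with $|A|=1$ at the origin. It is minimal because $\theta\to0$. By (G1) it is an entire graph with small Lipschitz constant, and hence a plane. This contradiction proves $\rho|A|\le C$.

**Step 2: the angle on bounded time intervals.** Embed a compact neighbourhood of $\overline U$ isometrically in a Euclidean space. The velocity of the flow is then $\mathbf H+E$, where $\mathbf H$ is the Euclidean mean curvature and $E$ is a bounded normal field. Let $G$ be the $m$-dimensional backward heat kernel, and put $Y=D^\perp\log G-\mathbf H$. For a nonnegative subsolution $\psi$ of the heat equation, Huisken's computation [H] gives
$$\frac d{dt}\int\psi G\le\int\psi G\,(-|Y|^2+E\cdot Y)\le C\int\psi G .$$
Apply this to $\psi=\sqrt{\theta^2+c^2}$ and let $c\to0$. For $0<t-t'\le1$ we get
$$|\theta(z,t)|\le C\int_{N_{t'}}|\theta(z',t')|\,(t-t')^{-m/2}\,e^{-\frac{|z-z'|^2}{4(t-t')}}\,dV(z').\tag{5.2}$$

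Take $t'=0$, and write $\rho_0$ for $\rho$ at time zero. By the area bound in (G1), the region $\{\rho_0(z')\ge\rho_0(z)/2\}$ contributes at most $C\varepsilon_0^m\rho_0(z)^{1-m}$.

On the complementary region, $|z-z'|\ge c\rho_0(z)$, so the kernel is at most $C\rho_0(z)^{-m}$. The integral of $|\theta(\cdot,0)|$ over that region is at most $C\varepsilon_0^m\rho_0(z)$. Therefore
$$|\theta|\le C\varepsilon_0^m\rho_0^{1-m}\qquad(t\le1).$$

Since $\|\theta(\cdot,0)\|_{L^1}\le C\varepsilon_0^m$, (5.2) and the maximum principle also give $|\theta|\le C\varepsilon_0^m$ for all $t\ge1$. By (5.1), $|\dot x|\le C\varepsilon_0^m=o(|x(0)|)$. Hence $\varepsilon(t)/\varepsilon_0\to1$ uniformly on bounded time intervals. This proves the required angle bounds on every bounded interval.

**Step 3: the angle for all time.** We show that $Q(t)=\varepsilon(t)^{-m}\max_{N_t}|\theta|$ is uniformly bounded for $t\ge1$. Suppose not. Choose $Q_i\to\infty$ so slowly that $Q_i\le\max_{t\ge1}Q$ and $Q_i\sup_t(\varepsilon^m/|x|)\to0$. Let $t_i\ge1$ be the first time with $Q(t_i)=Q_i$. By Step 2, $t_i\to\infty$.

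By (5.1), $\dot\varepsilon/\varepsilon\to0$ uniformly on $[1,t_i]$. So the functions
$$\vartheta_i(\cdot,s)=\frac{\theta(\cdot,t_i+s)}{Q_i\,\varepsilon(t_i)^m}$$
satisfy $|\vartheta_i|\le1+o(1)$ on bounded intervals of $s\le0$, and $\max|\vartheta_i(\cdot,0)|=1$.

By (3.2), Step 1 and the interior estimates, the shifted flows converge smoothly to the static flow $X$ away from the nodes. Thus $\vartheta_i$ subconverges there to a bounded ancient solution $\vartheta$ of the heat equation.

The nodes are removable singularities. Indeed, let $d$ be the distance in $X_b$ to a node. The cutoffs $\chi(\log d/\log\sigma)$ have gradient and Laplacian tending to zero in $L^1$ as $\sigma\to0$. For $m=2$ this uses that $\Delta\log d$ is bounded near the node. So $\vartheta$ solves the heat equation distributionally on the closed manifold $X_b$.

Expanding in eigenfunctions shows that a bounded ancient solution on $X_b$ is constant. Divide the second inequality of (3.7) by $Q_i\varepsilon(t_i)^m$ and pass to the limit. This shows that the constant is zero.

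Since $\vartheta_i$ is bounded and small balls have small area, $\|\vartheta_i(\cdot,-1)\|_{L^1}\to0$. Now (5.2) gives $\max|\vartheta_i(\cdot,0)|\to0$, a contradiction. ∎

## 6. Reduction to an ODE

Along a controlled flow, normalise the functions $u_b$ by (2.4), and put
$$\bar u_b=\int_{X_b}\zeta u_b\Big/\int_{X_b}\zeta .$$
Let $\tilde x$ be the orthogonal projection of $(\bar u_b)$ to $\mathbb V$.

**Theorem 6.1.** *Given $\mathcal K$ and $K$, let $N_0$ be $K$-regular, with $\hat x(0)\in\operatorname{int}\mathcal K$ and $\varepsilon_0$ sufficiently small. Then the flow exists and is controlled up to the first time $T\le\infty$ at which $\hat x$ reaches $\partial\mathcal K$. On $[0,T)$,*
$$D(N_t)=o(1),\qquad|\tilde x-x|\le C\varepsilon^m,\qquad\frac{d\tilde x}{dt}=-\varepsilon^m\big(\nabla\mathcal E(\hat x)+o(1)\big).\tag{6.1}$$
*If $m=2$, the last error is $O(1/\ell)$. If $T=\infty$, then $\varepsilon(t)\to0$.*

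*Proof.* Consider an interval on which the flow is controlled. By Proposition 5.1, Proposition 4.2 applies to every slice with one constant $K'$. This gives $D(N_t)=o(1)$. Integrating (4.1) gives $|\tilde x-x|\le C\varepsilon^m$. By (2.4),
$$\frac{d\bar u_b}{dt}\int\zeta=\int\zeta\theta+\int\dot\zeta\,(u_b-\bar u_b).$$
The function $\dot\zeta$ is $O(|\dot x|/|x|)$ by (5.1). It is supported on a set of volume $O(\varepsilon^m)$, on which $|u_b-\bar u_b|\le C|x|$ by (4.1). Since $|\dot x|\le C\varepsilon^m$, the last integral is $O(\varepsilon^{2m})$. Also $\int\zeta=V_b+O(\varepsilon^m)$. Proposition 4.2(c) now gives (6.1).

We have $\langle\nabla\mathcal E(\hat x),\hat x\rangle=\frac{m+2}2\mathcal E(\hat x)\ge c>0$, and $\tilde x=x+o(|x|)$. Therefore
$$\frac d{dt}|\tilde x|\le-c\,\varepsilon^m.\tag{6.2}$$
For small $\varepsilon_0$, it follows that $\varepsilon(t)\le\frac32\varepsilon_0$ and $D(N_t)\le\delta/2$. Both improve strictly on the definition of a controlled flow.

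Suppose that the maximal controlled interval has a finite endpoint $T$. Since $|\dot\varepsilon|/\varepsilon$ is bounded, $\varepsilon$ is bounded below on $[0,T)$. So $|A|$ is bounded, and the flow extends smoothly past $T$. It stays exact. By continuity of $x$ and $D$, it stays controlled a little longer unless $\hat x(T)\in\partial\mathcal K$.

Finally, if $T=\infty$, then (6.2) forces $\varepsilon\to0$. ∎

Put $\nu=\tilde x/|\tilde x|=\hat x+o(1)$, and define a new time by $d\tau=\varepsilon^m|\tilde x|^{-1}dt$. Then (6.1) becomes
$$\frac{d\nu}{d\tau}=-\nabla^S\mathcal E(\nu)+o(1),\qquad\frac{d\log|\tilde x|}{d\tau}=-\frac{m+2}2\mathcal E(\nu)+o(1),\tag{6.3}$$
where $\nabla^S$ is the gradient on $S$. The errors are uniformly small when $\varepsilon_0$ is small. If $T=\infty$, they tend to zero, and the second equation shows that $\tau\to\infty$.

**Proposition 6.2.** *In Theorem 6.1, suppose that $T=\infty$. Suppose also that $\nu$ eventually stays in a compact subset of $S^+$ containing exactly one critical point $\xi$. Then the flow pinches with profile $\xi$.*

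*Proof.* For any $\tau_i\to\infty$, the curves $\nu(\tau_i+\cdot)$ subconverge to a complete gradient trajectory in that compact set. This trajectory tends to $\xi$ in both time directions, so it is constant. Hence $\nu\to\xi$ and $\hat x\to\xi$.

The interior estimates give $|\nabla^kA|\le C_k\rho^{-1-k}$ for $t\ge1$. Together with $D(N_t)\to0$ and (G1), this proves properties 1 and 2. Since $\varepsilon|A|\le C\varepsilon/\rho$ is small where $r\gg\varepsilon$, property 2 gives the limit of $\varepsilon\max|A|$.

For $t\ge2$ we have $|\theta|\le C\varepsilon(t)^m$ on $[t-1,t]$, and the geometry there is bounded at scale $\varepsilon(t)$. The interior gradient estimate for the heat equation gives $|H|=|\nabla\theta|\le C\varepsilon^{m-1}$. This proves property 4.

It remains to prove property 3. If $m\ge3$, then
$$\frac d{dt}|\tilde x|=-(\mu+o(1))|\tilde x|^{m/2}.$$
Integrating gives $\varepsilon^{2-m}=(1+o(1))\frac{m-2}2\mu t$.

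If $m=2$, then $\nabla\mathcal E$ is a self-adjoint linear map with eigenvector $\xi$. So $a=\langle\tilde x,\xi\rangle=(1+o(1))\varepsilon^2\ell$ satisfies
$$\dot a=-\frac1\ell\big(\mu\langle x,\xi\rangle+O(\varepsilon^2)\big)=-\frac a\ell\big(\mu+O(1/\ell)\big).$$
Define a large number $l$ by $a=le^{-2l}$. Then $l=\ell+o(1)$, and
$$\frac d{dt}(l^2-l)=\mu+O(1/l).$$
This first gives $l\sim\sqrt{\mu t}$, and then $l^2=\mu t+O(\sqrt t)$. Hence $\log(1/\varepsilon)=\sqrt{\mu t}+O(1)$. ∎

## 7. Proofs of the main theorems

**Proof of Theorem B(a).** Choose a closed ball $B\subset S^+$ about $\xi$ in which $\xi$ is the only critical point and the strict minimum. For small $c>0$, the set
$$\mathcal W=\{\nu\in B:\mathcal E(\nu)\le\mathcal E(\xi)+c\}$$
lies in the interior of $B$, and $|\nabla^S\mathcal E|$ is bounded below on $\partial\mathcal W$. So $\mathcal W$ is forward invariant under (6.3) when the error is small. (If $n=2$, then $S^+$ is a single point, and this is trivial.)

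By compactness, there is a time $\tau_1$ at which all exact trajectories from $\mathcal K_0$ lie in $\operatorname{int}\mathcal W$. Let $\mathcal K\subset S^+$ be a compact neighbourhood of $\mathcal W$ and of these trajectory segments.

Fix any $K$. Let $N_0$ be $K$-regular, with $\varepsilon_0$ small and $\hat x(0)$ close to $\mathcal K_0$. By Gronwall's inequality, $\nu$ stays close to an exact trajectory from $\mathcal K_0$ for $\tau\le\tau_1$. Afterwards it stays in $\mathcal W$. So $\hat x$ never reaches $\partial\mathcal K$. Theorem 6.1 gives $T=\infty$, and Proposition 6.2 applies.

By the last paragraph of §3.2, for a suitable $K$ these initial data include $N^x$ and all its sufficiently $C^2$-small Hamiltonian perturbations. ∎

**Proof of Theorem B(b).** We use Ważewski's shooting argument. By (a), we may assume that the Morse index $k$ of $\xi$ is positive. Take normal coordinates $(\alpha,\alpha')$ at $\xi$ along the negative and positive eigenspaces of the Hessian. Consider a small box $\{|\alpha|\le c,\ |\alpha'|\le c\}$, and let $\mathcal K$ be a compact neighbourhood of it.

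Choose $c$ small, and then $\varepsilon_0$ small. By (6.3), within the box:

- $|\alpha|$ has positive derivative where $|\alpha|\ge c/4$;
- $|\alpha'|$ has negative derivative where $|\alpha'|=c$.

Start the flow at $N^x$, with $\varepsilon=\varepsilon_0$ and $\hat x=(\alpha_0,0)$, where $|\alpha_0|\le c/2$. Suppose that for every $\alpha_0$ the curve $\nu$ reaches the boundary of the box. It must do so transversally, through the face $|\alpha|=c$. By continuous dependence of smooth flows on their initial data, the exit value of $\alpha$ is a continuous map from the disc $\{|\alpha_0|\le c/2\}$ to $\mathbb R^k\setminus\{0\}$.

On the boundary sphere of the disc, $|\alpha|$ increases from the start. So the flow itself gives a homotopy in $\mathbb R^k\setminus\{0\}$ from this map to one that is close to the inclusion. But the inclusion of the sphere does not extend over the disc, a contradiction.

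Hence for some $\alpha_0$ the curve $\nu$ stays in the box. For this flow $T=\infty$, and Proposition 6.2 applies. ∎

**Proof of Theorem B(c).** Put
$$y_j=x_j-x_{j+1},\qquad k_j=\sum_{e^-=j}\kappa_e>0,\qquad\Phi_j=k_jy_j^{m/2},\qquad\Phi_0=\Phi_n=0 .$$
On $\overline{S^+}$ the negative gradient flow of $\mathcal E|_S$ reads
$$\frac{dy_j}{d\tau}=\frac{\Phi_{j-1}-\Phi_j}{V_j}+\frac{\Phi_{j+1}-\Phi_j}{V_{j+1}}+\frac{m+2}2\,\mathcal E\,y_j .$$
Thus $dy_j/d\tau\ge-Cy_j$, so $S^+$ and its closure are forward invariant. At a boundary point, some $y_j=0$ has a positive neighbour, and then $dy_j/d\tau>0$. So the boundary contains no critical point.

A minimiser of $\mathcal E$ on $\overline{S^+}$ is critical, by invariance. It therefore lies in $S^+$ and is a local minimum of $\mathcal E|_S$.

For uniqueness, note that a critical point satisfies $\Phi_b-\Phi_{b-1}=\mu V_bx_b$. Summing over $b\le j$ gives
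$$k_jy_j^{m/2}=\frac{\mu}{\sum_bV_b}\sum_{b\le j<b'}V_bV_{b'}(x_b-x_{b'})=\mu\,(\mathsf My)_j ,$$
where $\mathsf M$ is a fixed matrix with positive entries.

For $m=2$, the Perron–Frobenius theorem shows that a positive solution is unique up to scale. For $m\ge3$, rescale two positive solutions $y,y^*$ so that $\mu=1$ for both. Then $\sigma=\max_jy_j/y_j^*$ satisfies $\sigma^{m/2}\le\sigma$, so $\sigma\le1$. By symmetry, $y=y^*$.

Hence $\overline{S^+}$ contains exactly one critical point, and every trajectory in $S^+$ converges to it. ∎

**Proof of Theorem A.** Put $\Lambda=V_1^{-1}+V_2^{-1}$. Here $S^+$ is a single point $\xi$, with $y_e(\xi)=\Lambda^{1/2}$ and $\mu=\Lambda^{(m+2)/4}\sum_e\kappa_e$. Apply Theorem B and set $s=\Lambda^{1/4}\varepsilon$. ∎

## 8. Examples

**Surfaces.** Smooth compact complex curves in a hyperkähler four-manifold become special Lagrangians of one phase after hyperkähler rotation. So the results apply to connected nodal curves with smooth components, for instance in a K3 surface with any Ricci-flat Kähler metric.

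Here $\nabla\mathcal E=\pi\mathcal L$, where
$$(\mathcal Lx)_b=V_b^{-1}\sum_{b'\ne b}\#(X_b\cap X_{b'})\,(x_b-x_{b'})$$
is the weighted Laplacian of the intersection graph. Let $\Lambda>0$ be a simple eigenvalue of $\mathcal L$ whose eigenvector takes different values at adjacent vertices. Order each node so that $y_e>0$ on this eigenvector. Theorem B(b) then gives a flow with
$$\max|A|\asymp e^{\sqrt{\pi\Lambda t}} .$$
If $\Lambda$ is the least positive eigenvalue, Theorem B(a) shows that this behaviour is stable.

**Compact simply connected examples in every dimension.** Let $k=1$ if $m$ is even, and $k=2$ if $m$ is odd. Then $d=m+1+k$ is even. The hypersurface
$$M=\{z_0^d-z_1^d+z_2^d+\dots+z_m^d+z_{m+1}^{d/k}=0\}\subset\mathbb P(1,\dots,1,k)$$
is a smooth simply connected Calabi–Yau $m$-fold. Give it Yau's Ricci-flat metric in the hyperplane class.

Let $c$ be complex conjugation, and put
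$$h=\operatorname{diag}(1,1,\alpha,\dots,\alpha,\alpha^{k+2}),\qquad\alpha=e^{2\pi i/d}.$$
Then $c$ and $hc$ are antiholomorphic involutions of $M$. They are isometries, by uniqueness of the Ricci-flat metric. So each component of their fixed sets is a special Lagrangian of some constant phase.

A fixed point of $h$ on $M$ has either $z_2=\dots=z_{m+1}=0$, or $z_0=z_1=z_{m+1}=0$. The second locus has no real points, because $d$ is even. So the only common fixed points of $c$ and $hc$ are $[1:\pm1:0:\dots:0]$.

At these points $z_2,\dots,z_{m+1}$ are local coordinates in the chart $z_0=1$. In them, the two fixed sets are
$$\mathbb R^m\qquad\text{and}\qquad\operatorname{diag}\big(e^{i\pi/d},\dots,e^{i\pi/d},e^{i\pi(k+2)/d}\big)\mathbb R^m .$$
The eigenspaces of $dh$ are orthogonal and invariant under $c$. So a real change of coordinates within them makes the frame unitary without changing this description. The angles sum to $\pi(m-1+k+2)/d=\pi$.

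Let $X_1$ and $X_2$ be the components of the two fixed sets through $[1:1:0:\dots:0]$. Normalise $\Omega$ to be real on $X_1$. Since the angles sum to $\pi$, it is also real on $X_2$. The two components meet in one or two points, and each point satisfies the angle criterion with $e^-=1$. Theorem A therefore gives the following.

**Corollary C.** *For every $m\ge2$ there is a compact simply connected Calabi–Yau $m$-fold containing an embedded Lagrangian whose mean curvature flow exists for all time, with $\max|A|\to\infty$ and $\max|H|\to0$. The same holds for all sufficiently small Hamiltonian perturbations of this Lagrangian.*

## References

[H] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[HKKP] F. Haiden, L. Katzarkov, M. Kontsevich, P. Pandit, *Semistability, modular lattices, and iterated logarithms*, arXiv:1706.01073.

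[IJO] Y. Imagi, D. Joyce, J. Oliveira dos Santos, *Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\mathbb C^m$*, Duke Math. J. 165 (2016); arXiv:1404.0271.

[J] D. Joyce, *Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications*, J. Differential Geom. 63 (2003).

[L] G. Lawlor, *The angle criterion*, Invent. Math. 95 (1989).

[Lam] S. T. Lam, *Semistability and asymptotics of geometric flows*, arXiv:2606.09235.

[LO] J. D. Lotay, G. Oliveira, *Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry*, J. Eur. Math. Soc.

[LT] P.-H. Lee, C.-J. Tsai, *Infinite-time singularities with vanishing mean curvature for Lagrangian mean curvature flow in Gibbons–Hawking spaces*, arXiv:2606.28767.

[N] A. Neves, *Singularities of Lagrangian mean curvature flow: zero-Maslov class case*, Invent. Math. 168 (2007).

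[Sm] K. Smoczyk, *A canonical way to deform a Lagrangian submanifold*, arXiv:dg-ga/9605005; and *Mean curvature flow in higher codimension: introduction and survey*, in Global Differential Geometry, Springer, 2012.

[SS] M. Stolarski, W.-B. Su, *Existence of Lagrangian mean curvature flow singularities with bounded mean curvature*, arXiv:2611.06248.

[STW] W.-B. Su, C.-J. Tsai, A. Wood, *Infinite-time singularities of the Lagrangian mean curvature flow*, arXiv:2401.02228.

[Sz] G. Székelyhidi, *Generic neck pinch singularities along 2D Lagrangian mean curvature flow*, arXiv:2602.15771.
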